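\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\USC{\mathcal{USC}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\Har{\mathcal{H}}
\def\G{\mathscr{G}}
\def\bs{b_{\mathrm s}}
\def\bfr{b_{\mathrm f}}
\def\ts{t_{\mathrm s}}
\def\tf{t_{\mathrm f}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\begin{document}
\title[Harmonic functions and conformal dimension]{Harmonic functions and the conformal dimension of unconstrained Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic functions of growth order at most $d$ on the unbounded Sierpinski carpet form a space of dimension comparable to $d^{Q-1}$, where $Q$ is the Ahlfors regular conformal dimension of the carpet. The result holds on every unconstrained Sierpinski carpet ($\USC$) whose holes have disjoint closures, and for all uniformly elliptic conductivities. We also find the decay rate of the eigenvalues of the harmonic restriction operator, and show that $Q$ varies continuously when the cells slide and the holes move continuously.
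\end{abstract}

\maketitle

\section{Introduction}
In \cite{CQ1,CQ2}, Cao and Qiu showed that an unconstrained Sierpinski carpet ($\USC$) carries exactly one normalized self-similar $D_4$-symmetric resistance form, and they determined when the associated diffusions converge as the cells slide. For carpets built on a grid, existence and uniqueness go back to \cite{BB1,KZ,BBKT}; see also the recent homogenization theorem of \cite{CCQ}. The diffusion is thus an invariant of the carpet, and one would like to know which geometric quantities can be read from it.

A central such quantity is the \emph{Ahlfors regular conformal dimension} $Q=Q(K)$, the infimum of those $p$ for which $K$ is quasisymmetric to an Ahlfors $p$-regular space. Its value is unknown even for the standard carpet, where it is strictly smaller than the Hausdorff dimension \cite{KL}. It is the critical exponent for combinatorial $p$-moduli \cite{CP,Ki}, which is one reason for the current interest in nonlinear $p$-energies \cite{MS,Y}. From the diffusion itself one has Kigami's upper bound on $Q$ by the spectral dimension \cite{Ki}, while the analogous conformal walk dimension always equals $2$ \cite{KM}.

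Our first theorem recovers $Q$ exactly from the harmonic functions of the diffusion. Let $K_\infty=\bigcup_{n\geq0}k^nK$ be the unbounded carpet, where $1/k$ is the contraction ratio, and let
\[
\Har_d=\big\{u\text{ harmonic on }K_\infty:\ u(x)=O(|x|^d)\text{ as }|x|\to\infty\big\}.
\]
We say that $K$ has \emph{separated holes} if the bounded components of $\mathbb R^2\setminus K$ have disjoint closures. This excludes only isolated corner-to-corner contacts between cells. It holds for the standard carpet and for all planar carpets of \cite{BBKT}.

\begin{thm}\label{thm1}
Let $K$ be a $\USC$ with separated holes. There is $C\geq1$ such that
\[
C^{-1}d^{\,Q-1}\leq\dim\Har_d\leq C\,d^{\,Q-1}\quad\text{ for every }d\geq1.
\]
The same holds for any Borel conductivity $a:K_\infty\to[\Lambda^{-1},\Lambda]$, with $C$ depending only on $K$ and $\Lambda$.
\end{thm}

Estimating $\dim\Har_d$ is the carpet version of a problem of Yau. On $n$-manifolds of nonnegative Ricci curvature, Colding and Minicozzi \cite{CM1,CM2} and Li \cite{Li} proved $\dim\Har_d\leq Cd^{n-1}$, and in these arguments the exponent comes from volume growth. Theorem \ref{thm1} shows that on a carpet the role of $n$ is played by the conformal dimension. To our knowledge, neither inequality was known for the standard carpet.

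Second, we give the corresponding statement on the compact carpet. Let $A$ be the operator $Au(x)=u(x/k)$, acting on continuous functions on $K$ that are harmonic away from the top and right sides. On the Sierpinski gasket, its analogue is the harmonic extension matrix, with eigenvalues $1,\frac35,\frac15$. On the carpet no formula is available; see \cite{BKS} for a numerical study of harmonic functions there.

\begin{thm}\label{thm2}
Let $K$ be a $\USC$ with separated holes. Then $A$ is compact and has infinitely many nonzero eigenvalues. Listed by decreasing modulus and with algebraic multiplicity, they satisfy
\[
\exp\big(-Cm^{1/(Q-1)}\big)\leq|\lambda_m|\leq C\exp\big(-C^{-1}m^{1/(Q-1)}\big)\quad\text{ for every }m\geq1.
\]
\end{thm}

The method yields two more results. With an arbitrarily small loss in the exponent, the upper bound of Theorem \ref{thm1} needs neither planarity nor self-similarity (Theorem \ref{thm53}). Also, $Q$ is continuous under sliding as long as the holes move continuously (Theorem \ref{thm71}); upper semicontinuity for uniformly quasi-self-similar spaces is due to Cavallucci \cite{Ca}. Our lower bound does use planarity, and we do not know whether it holds on the Menger sponge.

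The paper is organized as follows.

Sections \ref{sec2} and \ref{sec3} are preliminary. We introduce partitions of the carpet into cells of varying size, and collect the properties of harmonic functions that follow from the resistance estimates of \cite{CQ2}.

In Section \ref{sec4}, we ask how many cells a partition needs if every crossing of the square is to take $\ell$ steps. The answer is of order $\ell^Q$ when holes must be avoided, and of order $\ell^{Q/(Q-1)}$ when they may be jumped. The proof rests on a duality between these two problems. It has antecedents in the length--area duality for square tilings \cite{Sch}, the multiplicative inequalities obtained by reflection in \cite{BK,AE}, and the counting of cells over all scales in \cite{BS}. Our treatment of cells lying off the grid is modelled on the building bricks of \cite{CQ2}.

In Section \ref{sec5}, partitions of the first kind give the upper bound, by a volume comparison in the manner of \cite{CM1,Li,Kl}. In Section \ref{sec6}, partitions of the second kind give the lower bound. There we use the principle that fast growth in two dimensions forces many sign changes; see \cite{NPS} for surfaces, and \cite{BCG} for a related topological count on planar graphs. Finally, Section \ref{sec7} contains the applications to eigenvalues and to sliding.

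\section{Carpets, trees and chains}\label{sec2}
In this section, we fix the geometric notation. Let $\square=[0,1]^2$, let $L_1,L_2,L_3,L_4$ be its bottom, right, top and left sides, and let $\G$ be its group of isometries.

\begin{definition}[\cite{CQ1,CQ2}]
Let $k\geq3$, $N<k^2$, and $\Psi_i(x)=x/k+c_i$ for $1\leq i\leq N$. Suppose that the squares $\Psi_i\square$ have disjoint interiors, and that their union $F$ is connected, is $\G$-invariant, and satisfies $L_1\subset F\subset\square$. The attractor $K$ of $\{\Psi_i\}$ is called a $\USC$.
\end{definition}

\noindent\textbf{Basic settings and notation.}

(a). We take $\Psi_1(x)=x/k$. For a word $w=w_1\cdots w_n$ in the letters $1,\dots,N$, let $|w|=n$, $\Psi_w=\Psi_{w_1}\circ\cdots\circ\Psi_{w_n}$, and
\[
\square_w=\Psi_w\square,\qquad K_w=\Psi_wK,\qquad s_w=k^{-n},\qquad x_w=\Psi_w(0).
\]
We call $\square_w$ an \emph{$n$-square}. We have $\partial\square_w\subset K_w=K\cap\square_w$. The group $\G$ permutes the $n$-squares, and so acts on words. Each side of $\square$ is lined by a row of $k^n$ $n$-squares.

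(b). A word $v$ is a \emph{neighbor} of $w$ if $|v|=|w|$ and $\dist(\square_v,\square_w)\leq s_w$. A word has at most $25$ neighbors. A prefix of a neighbor of $w$ is a neighbor of a prefix of $w$.

(c). $B(x,r)$ is the open Euclidean ball in $K$. By \cite[Lemma 5.1]{CQ2}, there is $C_G$ such that any $x,y\in K$ are joined in $K$ by a path of length at most $C_G|x-y|$.

(d). The components $H$ of $\square\setminus F$ are the \emph{first holes}, and the sets $\Psi_wH$ are the \emph{holes of $w$}. Since $F$ is connected, the boundary of a hole is a connected finite union of segments in $K$. A hole of $w$ is at distance at least $s_w/k$ from $\partial\square_w$. We assume throughout that $K$ has separated holes. Hence there is $c_0\in(0,1]$ such that, for all $n$,
\begin{equation}\label{sep}
\begin{gathered}
\text{the holes of the words of length less than $n$ are at distance}\\
\text{at least $c_0k^{-n}$ from each other and from $\partial\square$.}
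\end{gathered}
\end{equation}

(e). Unless stated otherwise, the positive constants $c,C$, and those implicit in $\asymp$, depend only on $K$ and the ellipticity constant $\Lambda$.

\begin{definition}
(a). A \emph{tree} $\T$ is a finite, possibly empty, set of words closed under taking prefixes. A \emph{leaf} of $\T$ is a word outside $\T$ all of whose proper prefixes lie in $\T$. The \emph{size} $|\T|=1+(N-1)\#\T$ is the number of leaves. To \emph{plant} a tree $\T'$ at $w$ is to add the words $wv$, $v\in\T'$, and the proper prefixes of $w$.

(b). The \emph{tiles} of $\T$ are the squares of its leaves and the closures of the holes of its words.

(c). A \emph{free chain} is a finite sequence of tiles in which consecutive tiles intersect. It is \emph{solid} if all its tiles are squares of leaves. We refer to free and solid as the two \emph{types} of chain. The \emph{length} of a chain is its number of terms. A chain \emph{joins} any set meeting its first tile to any set meeting its last tile.
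\end{definition}

The tiles cover $\square$, and the squares among them cover $K$. Distinct tiles meet only in boundary points, which belong to $K$, and each tile meets $K$ in a path connected set. If $\T\subset\T'$, each tile of $\T'$ lies in a tile of $\T$. So a chain of $\T'$ \emph{projects} to a chain of $\T$ of the same type and length.

Adjacent tiles can have very different sizes. To deal with this we use the larger tree
\[
\T^*=\big\{w:\ \dist(\square_w,\square_v)\leq20s_w\text{ for some }v\in\T\text{ with }|v|=|w|\big\},
\]
which satisfies $|\T^*|\leq C|\T|$. Put
\[
c_1=\min\{C_G^{-1},k^{-2}/2\},\qquad N_w=\{x\in K:\dist(x,K_w)<c_1s_w\}.
\]

\begin{lemma}\label{pad}
Let $w$ be a leaf of $\T^*$.

(a). The square of each neighbor of $w$ lies in a square tile of $\T$. Any two points of $N_w$ are joined by a solid chain of $\T$ of length at most $25$.

(b). If $v\in\T^*$ and $\dist(\square_v,\square_w)\leq10(s_v+s_w)$, then $s_v\geq s_w/4$.

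(c). As $w$ ranges over the leaves of $\T^*$, the overlap of the balls $B(x_w,10s_w)$ is bounded in terms of $k$.
\end{lemma}
\begin{proof}
(a). No neighbor of $w$ belongs to $\T$, which gives the first claim. A point of $N_w$ is joined to $K_w$ by a path in $K$ of length less than $s_w$. This path is covered by the squares of the neighbors of $w$, which gives the second.

(b). We may assume $|v|\geq|w|$. Choose $v'\in\T$ with $|v'|=|v|$ and $\dist(\square_v,\square_{v'})\leq20s_v$. The prefix of $v'$ of length $|w|$ lies in $\T$, and $w\notin\T^*$. Therefore $20s_w<\dist(\square_w,\square_{v'})\leq10s_w+32s_v$.

(c). If the balls of two distinct leaves meet, apply (b) to each leaf and the parent of the other. Their radii then differ by a factor of at most $4k$, and balls of one radius have bounded overlap.
\end{proof}

\begin{lemma}\label{level}
Let $S,S'\subset\square$ be continua, and suppose that every free chain of $\T$ joining them has length at least $M$. Let $f(x)$ be the least length of a free chain joining $S$ to $x$. For each integer $2\leq j<M$, there is a path connected set $Z_j\subset K$ on which $f\in\{j-1,j\}$, and which meets every path in $K$ from $S$ to $S'$.
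\end{lemma}
\begin{proof}
Label each tile by the least length of a free chain that starts at $S$ and ends with that tile. Labels of intersecting tiles differ by at most $1$. Tiles meeting $S$ have label $1$, and tiles meeting $S'$ have label at least $M$. So the union of the tiles with label $j$ separates $S$ from $S'$ in $\square$.

If a closed subset of $\square$ separates two points, then so does one of its components (the Phragm\'en--Brouwer property \cite[Chapter II]{W}). Hence a component $Z$ of this union separates $S$ from $S'$. The set $Z_j=Z\cap K$ has the required properties.
\end{proof}

\section{Review of harmonic functions}\label{sec3}
Let $(\E,\F)$ be the resistance form on $K$ given by \cite[Theorem 1]{CQ2}. It is strongly local, $\F$ is dense in $C(K)$, and $\E(f)=k^\theta\sum_i\E(f\circ\Psi_i)$ for some $\theta>0$. By \cite[Lemma 5.1 and Theorem 5.2]{CQ2},
\begin{equation}\label{morrey}
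|f(x)-f(y)|^2\leq C|x-y|^\theta\E(f)\quad\text{ for }f\in\F,\ x,y\in K,
\end{equation}
and for $x\in K$ and $0<r\leq2$ there is $\psi\in\F$ with $\psi(x)=1$, $\psi=0$ outside $B(x,r/2)$, and $\E(\psi)\leq Cr^{-\theta}$. By \eqref{morrey}, the function $\varphi=(2\psi\wedge1)\vee0$ satisfies
\begin{equation}\label{cutoff}
\varphi=1\text{ on }B(x,cr),\qquad\varphi=0\text{ outside }B(x,r/2),\qquad\E(\varphi)\leq Cr^{-\theta}.
\end{equation}

Write $\nu_{f,g}$ for the mutual energy measure, normalized by $\nu_{f,g}(K)=\E(f,g)$, and put $\nu_f=\nu_{f,f}$. We use locality and the Leibniz and truncation rules for these measures \cite[Section 3.2]{FOT}. A \emph{conductivity} is a Borel function $a$ with values in $[\Lambda^{-1},\Lambda]$. A function $u$ on an open set $\Omega\subset K$ is \emph{$a$-harmonic} if it agrees near each point with an element of $\F$, and
\[
\int a\,d\nu_{u,v}=0\quad\text{ for every }v\in\F\text{ with compact support in }\Omega.
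\]
The canonical diffusion corresponds to $a=1$.

Let $K^\circ=K\setminus(L_2\cup L_3)$, the interior of $K$ in $K_\infty$. By self-similarity, if $u$ is $a$-harmonic on $K^\circ$, then $u\circ\Psi_1$ is $(a\circ\Psi_1)$-harmonic on $K^\circ$. A function $u$ is $a$-harmonic on $K_\infty$ if $u(k^n\cdot)$ is $a(k^n\cdot)$-harmonic on $K^\circ$ for every $n\geq0$. Our estimates depend on $a$ only through $\Lambda$, so we simply say \emph{harmonic}. We write $\|u\|_E=\sup_E|u|$.

\begin{lemma}\label{harm}
Let $\Omega\subsetneq K$ be open, let $u$ be harmonic on $\Omega$, and let $t\in\mathbb R$.

(a). No component of $\{u>t\}$ is relatively compact in $\Omega$. In particular, $\|u\|_E=\|u\|_{\partial E}$ for compact $E\subset\Omega$.

(b). Let $B(x,r)\subset\Omega$, let $U$ be a union of components of $\{u>t\}\cap B(x,r)$, and let $g=(u-t)1_U$. Then
\begin{equation}\label{holder}
|g(x)-g(y)|\leq C\big(|x-y|/r\big)^{\theta/2}\|g\|_{B(x,r)}\quad\text{ for every }y\in B(x,r).
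\end{equation}
The same estimate holds for $g=u$.

(c). A locally uniform limit of $a$-harmonic functions on $\Omega$ is $a$-harmonic.
\end{lemma}
\begin{proof}
Let $U$ be a component as in (a), or a set as in (b), and put $g_\varepsilon=(u-t-\varepsilon)^+1_U$ for $\varepsilon>0$. Near each point of $\Omega$, respectively of $B(x,r)$, this function equals $0$ or $(u-t-\varepsilon)^+$. So it is locally in $\F$, and $d\nu_{u,g_\varepsilon}=d\nu_{g_\varepsilon}$ and $g_\varepsilon\,d\nu_{u,\varphi}=g_\varepsilon\,d\nu_{g_\varepsilon,\varphi}$ for $\varphi\in\F$.

(a). If $U$ is relatively compact, testing with $g_\varepsilon$ gives $\E(g_\varepsilon)=0$. Hence $g_\varepsilon=0$ for all $\varepsilon$, which is absurd.

(b). Take $\varphi$ as in \eqref{cutoff} and test with $\varphi^2g_\varepsilon$:
\[
\int a\varphi^2\,d\nu_{g_\varepsilon}=-2\int a\varphi g_\varepsilon\,d\nu_{g_\varepsilon,\varphi}.
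\]
By the Cauchy--Schwarz inequality and the Leibniz rule,
\begin{equation}\label{cacc}
\E(\varphi g_\varepsilon)\leq C\int g_\varepsilon^2\,d\nu_\varphi\leq Cr^{-\theta}\|g_\varepsilon\|_{B(x,r)}^2.
\end{equation}
For $y\in B(x,cr)$, apply \eqref{morrey} to $\varphi g_\varepsilon$ and let $\varepsilon\to0$. For other $y$ the estimate is trivial. The same computation applies to $u$ in place of $g_\varepsilon$.

(c). Apply \eqref{cacc} to the differences $u_n-u_{n'}$. It shows that $\varphi u_n$ converges in energy, so the equation passes to the limit.
\end{proof}

\section{A duality theorem}\label{sec4}
In this section, we determine the size of the smallest trees in which all crossings are long. The arguments are purely geometric.

\begin{definition}
Fix a type of chain, and let $\ell>0$.

(a). A tree is an \emph{$\ell$-barrier} if it is $\G$-invariant and every chain joining two opposite sides of $\square$ has length at least $\ell$.

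(b). A tree is \emph{$\ell$-taut} if every chain joining a point $x\in\partial\square$ to a point $y\in\square$ has length at least $\ell|x-y|$.

Let $b(\ell)$ and $t(\ell)$ be the least sizes of such trees. We write $\bs,\ts$ for solid chains and $\bfr,\tf$ for free chains. Statements without subscripts apply to each type.
\end{definition}

If a tree has the length property in (a) for one pair of opposite sides, the union of its eight images under $\G$ is an $\ell$-barrier. In particular $b\leq8t$. Moreover $b$ is nondecreasing, $b(1)=1$, and $b(\ell)\geq\ell$, since the squares along $L_1$ form a solid chain. The goal of the section is the following theorem.

\begin{theorem}\label{power}
We have $Q>1$, and for $\ell\geq1$,
\[
\bs(\ell)\asymp\ts(\ell)\asymp\ell^{\,Q},\qquad\bfr(\ell)\asymp\tf(\ell)\asymp\ell^{\,Q/(Q-1)}.
\]
\end{theorem}

\subsection{From barriers to taut trees}

\begin{lemma}\label{rows}
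For $\ell\geq1$,
\begin{equation}\label{doubling}
b(2\ell)\leq Nb(\ell),
\end{equation}
\begin{equation}\label{whitney}
t(\ell)\leq C\sum_{j\geq1,\ k^j<4k\ell}k^j\,b(4k^{1-j}\ell).
\end{equation}
In particular, $b$ and $t$ are finite.
\end{lemma}
\begin{proof}
Suppose that one $\ell'$-barrier is planted at each $j$-square of the row $R_j=[0,1]\times[0,k^{-j}]$. Then each tile lies in $R_j$ or in $\{x_2\geq k^{-j}\}$. Fold $R_j$ onto $\square$ by rescaling its squares and reflecting every second one in the vertical axis. This map is continuous, and sends tiles into tiles of the barrier. A chain in $R_j$ that meets both long sides of $R_j$, or has horizontal extent at least $2k^{-j}$, is folded to a chain meeting two opposite sides of $\square$. Such a chain therefore has length at least $\ell'$. In particular, a chain that starts on $L_1$ and reaches height $k^{-j}$ has at least $\ell'$ terms in $R_j$.

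To prove \eqref{doubling}, plant an $\ell$-barrier at each of the $N$ letters. A chain joining $L_1$ to $L_3$ has at least $\ell$ terms in the bottom row, and as many in the top row.

To prove \eqref{whitney}, for each $j$ in the sum plant a smallest $4k^{1-j}\ell$-barrier at every $j$-square along $\partial\square$. The resulting tree has the stated size. Consider a chain joining $x\in L_1$ to $y\neq x$; the other sides are treated in the same way. Choose $j\geq1$ with $4k^{-j}\leq|x-y|<4k^{1-j}$. It suffices to show that the length is at least $4k^{1-j}\ell$. This is trivial if $k^j\geq4k\ell$. Otherwise, the chain either reaches height $k^{-j}$, or stays in $R_j$ and has horizontal extent at least $3k^{-j}$. The first paragraph applies in both cases.
\end{proof}

Taut trees can be combined even when the squares carrying them are not aligned.

\begin{lemma}\label{glue}
Fix a type of chain.

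(a). Suppose that all tiles of a chain lie in $n$-squares at which $\ell$-taut trees have been planted. If the chain joins $x$ to $y$, and $x$ is on the boundary of an $n$-square, then its length is at least $\ell k^n|x-y|$.

(b). Suppose that $\ell$-taut trees have been planted at all neighbors of a word $w$. Consider a chain without repetitions that joins $L_4$ to $L_2$ and has a square tile meeting $\partial\square_w$. Then at least $c_0\ell/3$ of its terms lie in the squares of the neighbors of $w$.
\end{lemma}
\begin{proof}
(a). Split the chain into maximal runs contained in one $n$-square. Consecutive runs meet at a point on the boundary of both squares. Apply tautness to each run and use the triangle inequality.

(b). Let $x\in\partial\square_w$ lie in a square tile of the chain, and let $\Delta$ be the closed disc of radius $c_0s_w/3$ about $x$. If $\Delta$ meets $\square_v$ and $|v|<|w|$, then $\Delta$ meets $K_v$. So $v$ is a proper prefix of a neighbor of $w$, and is not a leaf. Thus a tile meeting $\Delta$ either lies in the square of a neighbor of $w$, or is a closed hole of a word shorter than $w$.

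By \eqref{sep}, at most one such hole meets $\Delta$, and if one does, then $\Delta$ misses $\partial\square$. In any case $\Delta$ misses $L_2$ or $L_4$. The hole occurs at most once in the chain. So, starting from the square containing $x$, we can follow the chain towards a side that $\Delta$ misses without passing through that hole. Stop at the first tile not contained in $\Delta$, and apply (a) to this part of the chain.
\end{proof}

\begin{lemma}\label{submult}
For $\ell,\ell'\geq1$ we have $b(\ell\ell')\leq Cb(\ell)t(\ell')$, where $C$ depends only on $k$ and $c_0$.
\end{lemma}
\begin{proof}
Let $\T$ be a smallest $\ell$-barrier. Enlarge $\T^*$ by planting a smallest $\ell'$-taut tree at every neighbor of every leaf of $\T^*$. The added prefixes are neighbors of words of $\T^*$, so the new tree has size at most $Cb(\ell)t(\ell')$.

Take a shortest chain of the new tree joining $L_4$ to $L_2$. Project it to $\T^*$ and erase loops. The result has length at least $\ell$. Since closed holes miss each other and $\partial\square$, at least $\ell/2$ of its terms are squares $\square_w$. For each of these, the original chain has a tile in $\square_w$ that meets $\partial\square_w$, and this tile must be a square. By Lemmas \ref{glue} (b) and \ref{pad} (c), the original chain has length at least $c\ell\ell'$. Now symmetrize and use \eqref{doubling}.
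\end{proof}

\subsection{Solid chains and free chains}

\begin{lemma}\label{area}
For $\ell,M\geq1$ we have $\bs(\ell)+\bfr(M)\geq\ell M/6$.
\end{lemma}
\begin{proof}
As $\bs(\ell)\geq\ell$, we may assume $M\geq4$. Let $\T$ be the union of a solid $\ell$-barrier and a free $M$-barrier, and apply Lemma \ref{level} to $L_4$ and $L_2$. Each $Z_j$ meets $L_1$ and $L_3$, so it meets at least $\ell$ square tiles. There are at least $M-2$ sets $Z_j$, and a tile meets at most three of them. Thus $|\T|\geq\ell(M-2)/3\geq\ell M/6$.
\end{proof}

The key step is that this inequality can be reversed for a suitable $M$.

\begin{proposition}\label{dual}
For every $\ell\geq1$ there is $M\geq1$ such that $\bs(\ell)\asymp\bfr(M)\asymp\ell M$.
\end{proposition}
\begin{proof}
Let the \emph{width} of a tree be the least length of a free chain joining $L_4$ to $L_2$.\smallskip

\emph{Step 1. If $\T^*$ has a solid chain of length less than $\ell$ joining $L_1$ to $L_3$, then there is a tree $\T'\supset\T$ of larger width with $|\T'|\leq|\T|+C\ell$.}\smallskip

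Let $\mathcal W$ be the set of leaves of $\T^*$ used by the chain, and let $\gamma=\bigcup_{w\in\mathcal W}\partial\square_w$. This is a connected subset of $K$ meeting $L_1$ and $L_3$. Fix once and for all a free $(78/c_0)$-taut tree. We obtain $\T'$ from $\T$ by planting it at every neighbor of every $w\in\mathcal W$.

To bound $|\T'|$, it suffices to show that the set $\mathcal V\subset\T^*$ of proper prefixes of words in $\mathcal W$ has at most $C\ell$ elements. Since $\gamma$ is connected and $\diam\gamma\geq1$, for $v\in\mathcal V$ the part of $\gamma$ within distance $s_v$ of $\square_v$ has length at least $s_v/2$. Hence
\[
\#\mathcal V\leq2\sum_{w\in\mathcal W}\int_{\partial\square_w}\ \sum_{v\in\mathcal V:\,\dist(x,\square_v)\leq s_v}s_v^{-1}\,|dx|.
\]
The inner sum has boundedly many terms of each level, and $s_v\geq s_w/4$ in each term by Lemma \ref{pad} (b). So it is at most $C/s_w$, and $\#\mathcal V\leq C\ell$.

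Next take a shortest free chain of $\T'$ joining $L_4$ to $L_2$. Each of its holes is preceded and followed by a square. So the union of its squares and its \emph{open} holes contains a path from $L_4$ to $L_2$. This path meets $\gamma$, and since $\gamma\subset K$ it does so in a square of the chain. By Lemma \ref{glue} (b), at least $26$ terms of the chain lie in the squares of the neighbors of some $w\in\mathcal W$. By Lemma \ref{pad} (a), two of them lie in the same tile of $\T$. The projection of the chain to $\T$ can therefore be shortened, and Step 1 follows.\smallskip

\emph{Step 2. Iteration.}\smallskip

Start from the empty tree, and apply Step 1 as long as possible. After $M-1$ applications we have a tree of width at least $M$ and size at most $C\ell M$, so $\bfr(M)\leq C_1\ell M$. The process must stop: otherwise Lemma \ref{area} would give $\bs(12C_1\ell)\geq C_1\ell M$ for all $M$. When it stops at a tree $\T$, we have $\bs(\ell)\leq8|\T^*|$. So, for the final value of $M$,
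\[
\bs(\ell)\leq C_2\ell M,\qquad\bfr(M)\leq C_2\ell M,
\]
with $C_2\geq1$. Lemma \ref{area} now gives $\bs(12C_2\ell)\geq C_2\ell M$ and $\bfr(12C_2M)\geq C_2\ell M$. The lower bounds follow from \eqref{doubling}.
\end{proof}

\subsection{Proof of Theorem \ref{power}}
We recall the description of $Q$ by moduli. For a word $v$, let $\Gamma_v$ be the family of paths in $K$ from $B(x_v,2s_v)$ to $K\setminus B(x_v,4s_v)$. A weight $\rho\geq0$ on the words of length $|v|+n$ is \emph{admissible} for $\Gamma_v$ if $\sum_{w:K_w\cap\gamma\neq\emptyset}\rho(w)\geq1$ for all $\gamma\in\Gamma_v$. Put
\[
\mathcal M_p(n)=\sup_v\ \inf\Big\{\sum_w\rho(w)^p:\ \rho\text{ is admissible for }\Gamma_v\Big\}.
\]
The space $K$ is compact, doubling and linearly connected. By the theorem of Carrasco Piaggio \cite[Theorems 1.3 and 3.12]{CP} (see also \cite{Ki}),
\begin{equation}\label{cp}
\lim_{n\to\infty}\mathcal M_p(n)=0\quad\Longrightarrow\quad Q\leq p.
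\end{equation}

\begin{proof}[Proof of Theorem \ref{power}]
\emph{Step 1. There is $\kappa>0$ such that $\bs(\ell)\asymp\ts(\ell)\asymp\ell^{1+\kappa}$ and $\bfr(\ell)\asymp\tf(\ell)\asymp\ell^{1+1/\kappa}$.}\smallskip

Define maps of $[0,\infty)$ to itself by
\[
\phi(x)=\log\bs(e^x)-x,\qquad\psi(x)=\log\bfr(e^x)-x.
\]
By \eqref{doubling} and monotonicity, each changes by at most $C(1+|x-x'|)$ between $x$ and $x'$. By Proposition \ref{dual}, $\psi(\phi(x))=x+O(1)$. It follows that $|\phi(x)-\phi(x')|\geq c|x-x'|-C$. Thus $\phi$ tends to infinity with bounded jumps, every point of $[0,\infty)$ is within bounded distance of its range, and $\phi(\psi(x))=x+O(1)$ as well.

If $x<x'$ and $\phi(x')<\phi(x)$, there is $x''\geq x'$ with $\phi(x'')=\phi(x)+O(1)$, which forces $x'-x\leq C$. Hence
\begin{equation}\label{incr}
\phi(x')-\phi(x)\geq c(x'-x)-C\quad\text{ for }x\leq x',
\end{equation}
and the same argument applies to $\psi$. In other words, $b(\ell/R)\leq CR^{-1-c}b(\ell)$ for $1\leq R\leq\ell$. The sum in \eqref{whitney} is therefore dominated by a geometric series, and $t\asymp b$.

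By Lemma \ref{submult}, $\phi$ and $\psi$ are now subadditive up to an additive constant. In particular,
\[
\psi\big(\phi(x)+\phi(x')\big)\leq x+x'+C.
\]
Applying $\phi$ and using \eqref{incr}, we get $\phi(x)+\phi(x')\leq\phi(x+x')+C$. So $\phi$ is additive up to a bounded error. Then $\lim_j2^{-j}\phi(2^jx)$ is additive, locally bounded, and within bounded distance of $\phi$. Thus $\phi(x)=\kappa x+O(1)$ with $\kappa>0$, and $\psi(x)=x/\kappa+O(1)$.\smallskip

\emph{Step 2. $1+\kappa\leq Q$.}\smallskip

Let $\varrho$ be an Ahlfors $p$-regular metric on $K$ quasisymmetric to the Euclidean one, scaled so that $\varrho(L_2,L_4)=1$. In the tree $\T=\{w:\diam_\varrho K_w>1/\ell\}$, every solid chain joining $L_4$ to $L_2$ has length at least $\ell$. Suppose that $\T$ is nonempty. The balls $B\big(\Psi_w(\frac1k,\frac1k),s_w/k\big)$, where $w$ is a leaf, are disjoint. The parent of each leaf lies in $\T$, so by quasisymmetry each of these balls contains a $\varrho$-ball of radius $c_\varrho/\ell$. Therefore $\bs(\ell)\leq8|\T|\leq C_\varrho\ell^p$, and $1+\kappa\leq p$.\smallskip

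\emph{Step 3. $Q\leq1+\kappa$.}\smallskip

Let $p>1+\kappa$. Fix a solid $\ell$-taut tree of size at most $C\ell^{1+\kappa}$ that contains all words of length at most $1$, and let $n_0$ exceed the lengths of its words. Given $v$, form $\T$ by planting this tree at every $|v|$-square meeting $E=\overline{B(x_v,4s_v)}$. Let $\mathcal W$ be the set of leaves $w$ of $\T^*$ with $K_w\cap E\neq\emptyset$. These satisfy $|v|+2\leq|w|\leq|v|+n_0$. The parent of each is near a planted word of the same length, in the sense of the definition of $\T^*$, so $\#\mathcal W\leq C\ell^{1+\kappa}$.

Let $\gamma\in\Gamma_v$, stopped so that it stays in $E$. Since $\diam\gamma\geq2s_v$, it contains a boundary point of a $|v|$-square, and a second point at distance at least $s_v$ from the first. By Lemma \ref{glue} (a), $\gamma$ meets $K_w$ for at least $\ell$ words $w\in\mathcal W$. For each of these, $\diam\gamma>8s_w$, so $\gamma$ contains a path of $\Gamma_w$.

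For $n\geq n_0$, let $\rho_w$ be an optimal weight for $\Gamma_w$ on the words of length $|v|+n$. It is supported on cells contained in $B(x_w,10s_w)$. The weight $\ell^{-1}\sum_{w\in\mathcal W}\rho_w$ is admissible for $\Gamma_v$, so Lemma \ref{pad} (c) gives
\[
\mathcal M_p(n)\leq C_p\,\ell^{1+\kappa-p}\max_{1\leq i\leq n_0}\mathcal M_p(n-i).
\]
Choose $\ell$ so large that the coefficient is at most $1/2$. Each $\mathcal M_p(n)$ is finite, so $\mathcal M_p(n)\to0$, and $Q\leq p$ by \eqref{cp}.
\end{proof}

\section{The upper bound}\label{sec5}
In this section, we use solid taut trees to bound $\dim\Har_d$ from above. We begin with a lemma that holds in any doubling metric space $(X,\varrho)$. Consider a vector space of continuous functions on $X$ with the following two properties.\smallskip

(H1). $\|u\|_E=\|u\|_{\partial E}$ for every nonempty compact set $E$.

(H2). There is a function $\omega$ with $\omega(0+)=0$ such that $|u(x)-u(y)|\leq\omega(\varepsilon)\|u\|_{B(x,r)}$ whenever $\varrho(x,y)\leq\varepsilon r$ and $\varepsilon<1$.

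\begin{lemma}\label{volume}
Let $V$ be such a space, of dimension $m<\infty$. Let $X_0\subset\cdots\subset X_J$ be compact sets such that $\|\cdot\|_{X_0}$ is a norm on $V$. Suppose that for $1\leq j\leq J$ the set $\partial X_{j-1}$ is covered by $m_j$ balls whose doubles lie in $X_j$. Then, for any Lebesgue measure on $V$,
\[
\vol\{\|u\|_{X_J}\leq1\}\leq\exp\Big(-mJ+C\sum_jm_j\Big)\vol\{\|u\|_{X_0}\leq1\},
\]
where $C$ depends only on $\omega$ and the doubling constant. Here (H1) and (H2) are needed only for sets and balls contained in $X_J$.
\end{lemma}
\begin{proof}
Let $U_j=\{u\in V:\|u\|_{X_j}\leq1\}$, and fix $\varepsilon$ with $\omega(\varepsilon)\leq1/10$. In each of the $m_j$ balls, of radius $r$ say, choose an $\varepsilon r$-net of bounded cardinality. Divide $U_j$ into at most $e^{Cm_j}$ classes, so that functions in one class differ by at most $1/10$ at all net points. By (H2) they differ by at most $3/10<e^{-1}$ on $\partial X_{j-1}$, and by (H1) also on $X_{j-1}$. Thus $U_j$ is covered by $e^{Cm_j}$ translates of $e^{-1}U_{j-1}$, and $\vol U_j\leq e^{Cm_j-m}\vol U_{j-1}$.
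\end{proof}

\begin{proposition}\label{upper}
$\dim\Har_d\leq Cd^{\,Q-1}$ for every $d\geq1$.
\end{proposition}
\begin{proof}
Put $J=\lceil2d\log k\rceil$ and $\ell=200J$. By Theorem \ref{power}, there is a solid $\ell$-taut tree $\T$ with $|\T|\leq CJ^Q$. For $x\in K$, let $f(x)$ be the least length of a solid chain joining $L_2\cup L_3$ to $x$. Then $f=1$ near $L_2\cup L_3$, and $f\geq\ell/2$ on $k^{-1}K$. For $0\leq j\leq J$, let $X_j$ be the closure of $\{f\geq\ell/2-60j\}$, so that
\[
k^{-1}K\subset X_0\subset\cdots\subset X_J\subset K^\circ.
\]

For each leaf $w$ of $\T^*$, cover $K_w$ by boundedly many balls of radius $c_1s_w/2$ centered in $K_w$. This gives at most $CJ^Q$ balls, and by Lemma \ref{pad} (a), $f$ varies by at most $25$ on the double of each. If one of these balls meets $\partial X_{j-1}$, then $f$ is within $25$ of $\ell/2-60(j-1)$ on its double. So the double lies in $X_j$, and the ball is used for only one $j$. Properties (H1) and (H2) are supplied by Lemma \ref{harm}.

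Now let $V\subset\Har_d$ have finite dimension $m$, and choose $n_0$ such that $\|\cdot\|_{k^{n_0}K}$ is a norm on $V$. Put $v_n=\vol\{u\in V:\|u\|_{k^nK}\leq1\}$. Lemma \ref{volume}, applied to the functions $u(k^{n+1}\cdot)$, gives
\[
v_{n+1}\leq\exp(-mJ+CJ^Q)\,v_n\quad\text{ for }n\geq n_0.
\]
On the other hand, $\|u\|_{k^nK}\leq C_Vk^{nd}\|u\|_{k^{n_0}K}$ on $V$, so $v_n\geq c_Vk^{-nmd}$. Letting $n\to\infty$, we get $mJ-CJ^Q\leq md\log k\leq mJ/2$. Hence $m\leq2CJ^{Q-1}$.
\end{proof}

In a general space, round annuli in a suitable metric can replace the taut tree.

\begin{theorem}\label{thm53}
Let $X$ be an unbounded, connected, proper metric space, with a vector space of continuous functions satisfying (H1) and (H2). Suppose that $X$ is quasisymmetric to a space of Assouad dimension less than $p$. Then the functions of growth order at most $d$ form a subspace of dimension $O(d^{\,p-1})$ as $d\to\infty$.
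\end{theorem}
\begin{proof}
Pass to the new metric. Properness and (H1) are unaffected, and (H2) persists with another $\omega$. A quasisymmetry of a connected space has a distortion function of power type \cite[Theorem 11.3]{He}, so growth order $d$ becomes growth order at most $Cd$.

Fix $o\in X$, and for $R>0$ let $X_j$ be the closed ball about $o$ of radius $R(1+j/J)$, $0\leq j\leq J$. Cover $X_J$ by $CJ^p$ balls of radius $R/(5J)$. Each meets at most one $\partial X_{j-1}$, and its double then lies in $X_j$. Apply Lemma \ref{volume} with $R=2^n$ and argue as above. For an $m$-dimensional subspace this gives $mJ\leq Cmd+CJ^p$. Take $J=\lceil2Cd\rceil$.
\end{proof}

For the harmonic functions of a diffusion, (H1) is the maximum principle and (H2) is a standard consequence of the scale invariant elliptic Harnack inequality. So Theorem \ref{thm53} covers, for example, the unbounded carpets of \cite{BB2} in every dimension.

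\section{The lower bound}\label{sec6}
In this section, we use free taut trees to construct harmonic functions of slow growth.\smallskip

\noindent\textbf{Basic setting in Section \ref{sec6}.} Let $P\subset L_2\cup L_3$ be a set of $m\geq1$ points, called \emph{poles}. Given a conductivity $a$ on $K$, let $V_P\subset\F$ be the space of minimizers of $\int a\,d\nu_u$ with prescribed values on $P$. It has dimension $m$, and its elements are harmonic on $K\setminus P$.\smallskip

If $u\in V_P$ and $u(x)>t$, then
\begin{equation}\label{pole}
x\text{ is joined to a pole by a path in }\{u>t\}.
\end{equation}
Indeed, take $t<t'<u(x)$. By Lemma \ref{harm} (a), either $x\in P$, or the closure of its component in $\{u>t'\}\setminus P$ contains a pole. So the component of $x$ in $\{u>t\}$ contains a pole, and this component is path connected.

\begin{proposition}\label{growth}
For each $\eta>0$ there is $C_\eta$, depending only on $K,\Lambda,\eta$, with the following property. If $u\in V_P$, $n\geq0$, $y\in K$ and $\dist(y,L_2\cup L_3)\geq\eta$, then
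\[
|u(k^{-n}y)|\leq\exp\big(C_\eta m^{1/(Q-1)}\big)\,\|u\|_{k^{-n-2}K}.
\]
\end{proposition}
\begin{proof}
Replace $u$ by $u(k^{-n}\cdot)$. It is then defined on $k^nK\supset K$, is harmonic on $K^\circ$, and satisfies \eqref{pole} with $m$ poles outside $K^\circ$. Put $\sigma=k^{-2}$. Suppose that
\[
\|u\|_{\sigma K}\leq\varepsilon\quad\text{ and }\quad|u(y)|>2^q\varepsilon
\]
for some $\varepsilon>0$ and some integer $q\geq1$. It suffices to prove $q\leq C_\eta m^{1/(Q-1)}$. Since $y=(y_1,y_2)\notin\sigma K$, we may assume $y_2>\sigma$; otherwise exchange the two coordinates in what follows.\smallskip

\emph{Step 1. We find $4m$ separated paths along which $|u|$ grows by the factor $2^q$.}\smallskip

Let $S=L_1\cup L_2\cup L_3$, and let $S'$ be the segment from $(0,\sigma/2)$ to $y$. Then $\dist(S,S')\geq\delta:=\min\{\eta,\sigma/2\}$. We have two paths in $K$ between $S$ and $S'$. One is $D=\{0\}\times[0,\sigma/2]$. The other, $D'$, runs from $y$ to $L_2\cup L_3$ inside $\{|u|>2^q\varepsilon\}$, and exists by \eqref{pole}.

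By Theorem \ref{power}, there is a free $(241m/\delta)$-taut tree $\T$ with
\begin{equation}\label{size}
|\T^*|\leq C_\eta m^{Q/(Q-1)}.
\end{equation}
Let $f$ and $Z_j$ be as in Lemma \ref{level}. For $1\leq i\leq4m$, choose a path $\gamma_i\subset Z_{60i}$ from $D$ to $D'$ that does not return to $D$. The sets
\[
G_i=\{x\in K:|f(x)-60i|\leq26\}
\]
are pairwise disjoint and miss $S$. By Lemma \ref{pad} (a), if $w$ is a leaf of $\T^*$ and $K_w$ meets $\gamma_i$, then $N_w\subset G_i$.\smallskip

\emph{Step 2. If $q$ is large, then half of the paths see both signs at one common level.}\smallskip

For $1\leq j\leq q$, let $x_{ij}$ be the first point of $\gamma_i$ at which $|u|=2^j\varepsilon$. Let $n_1$ be a large integer depending only on $K$ and $\Lambda$, specified below. Assign to $(i,j)$ a leaf $w$ of $\T^*$ and a word $v$ of length $n_1$ with $x_{ij}\in K_{wv}$. Pairs with the same $w$ have the same $i$. Call $(i,j)$ \emph{good} if some $(i,j')$ with $j'<j$ is assigned the same $(w,v)$. At most $N^{n_1}|\T^*|$ pairs are not good.

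Suppose, for a contradiction, that
\begin{equation}\label{contra}
2mq\geq N^{n_1}|\T^*|.
\end{equation}
Then there are $j$ and a set $I$ of $2m$ indices such that $(i,j)$ is good for all $i\in I$. Put $\tau=2^{j+1}\varepsilon$.

Fix $i\in I$, with $j'$ and $w$ as above, and write $x=x_{ij}$, $x'=x_{ij'}$ and $B=B(x,c_1s_w)$. Since $x\notin\sigma K$ and $c_1\leq\sigma/2$, we have $B\subset G_i\setminus D$. For large $n_1$ we also have $x'\in B$. Let $U$ be the union of the components of $\{u>-\tau\}\cap B$ that contain $x$ or $x'$. If $u\leq\tau$ on $U$, then \eqref{holder}, applied to $(u+\tau)1_U$, gives
\[
\tau/4\leq|u(x)-u(x')|\leq C\big(\sqrt2\,k^{-n_1}/c_1\big)^{\theta/2}\cdot2\tau.
\]
We choose $n_1$ so that this is impossible. Hence there is a path $\alpha_i^+$ in $B\cap\{u>-\tau\}$ from $x$ or $x'$ to a point where $u>\tau$. Applying the same argument to $-u$, we get a path $\alpha_i^-$ in $B\cap\{u<\tau\}$ from $x$ or $x'$ to a point where $u<-\tau$.\smallskip

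\emph{Step 3. This configuration cannot be drawn in the plane.}\smallskip

By \eqref{pole}, join the end of each $\alpha_i^\pm$ to a pole by a path in $\{\pm u>\tau\}$. Let $Y$ be the union of these paths. It is compact, misses $D$, and has at most $m$ components. Each component is path connected, and $u$ has constant sign on it.

Stop each $\alpha_i^\pm$ when it first meets $Y$. Since $\pm u>-\tau$ along $\alpha_i^\pm$, it stops in a component on which $\pm u>\tau$. Let $T_i$ be the union of the two stopped paths and the part of $\gamma_i$ up to $x_{ij}$. On that part, $|u|\leq\tau/2$. The sets $T_i\subset G_i$, $i\in I$, are disjoint. Each meets $D\cup Y$ only at three endpoints, which lie in $D$ and in two different components of $Y$. Each $T_i$ contains a finite topological tree with exactly these three endpoints.

In $D$ and in each component of $Y$, take a finite topological tree through the endpoints lying there, and contract it to a vertex. We obtain a simple planar bipartite graph with $6m$ edges and at most $2m+m+1$ vertices. Euler's formula requires $6m\leq2(3m+1)-4$, which is false.

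So \eqref{contra} fails, and $q\leq C_\eta m^{1/(Q-1)}$ by \eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The upper bound is Proposition \ref{upper}. For the lower bound, fix $m$ and $P$. For $n\geq2$, form the space $V_P$ for the conductivity $a(k^n\cdot)$, and rescale it to an $m$-dimensional space $V_n$ of functions on $k^nK$. Proposition \ref{growth} with $\eta=1/2$, applied at successive scales, gives
\begin{equation}\label{iter}
\|u\|_{k^jK}\leq\exp\big(Cjm^{1/(Q-1)}\big)\|u\|_K\quad\text{ for }u\in V_n,\ 0\leq j\leq n-1.
\end{equation}
If $u\in V_n$ vanishes on $K$, it therefore vanishes on $k^{n-1}K$. By Proposition \ref{growth} with $\eta$ arbitrarily small, and by continuity, it then vanishes on $k^nK$. So $\|\cdot\|_K$ is a norm on $V_n$.

Choose a basis $u_{n,1},\dots,u_{n,m}$ of unit vectors for this norm, each at distance $1$ from the span of the preceding ones. By \eqref{iter} and Lemma \ref{harm} (b), along a subsequence each $u_{n,i}$ converges locally uniformly on $K_\infty$. The limits are harmonic by Lemma \ref{harm} (c), and linearly independent by the choice of the bases. They satisfy \eqref{iter} for every $j$. Thus
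\[
\dim\Har_d\geq m\quad\text{ whenever }d\geq Cm^{1/(Q-1)}.
\]
Since $\Har_d$ always contains the constants, the lower bound follows for all $d\geq1$.
\end{proof}

\section{Applications: eigenvalues and sliding}\label{sec7}

\subsection{Proof of Theorem \ref{thm2}}
Here $a=1$. Let $\mathcal B$ be the space of complex continuous functions on $K$ that are harmonic on $K^\circ$, with the supremum norm. By Lemma \ref{harm}, $\mathcal B$ is a Banach space and $Au=u\circ\Psi_1$ is a compact operator on it. Let $E_d$ be the sum of the generalized eigenspaces of $A$ with $|\lambda|\geq k^{-d}$. By Theorem \ref{thm1}, it is enough to prove, after complexifying $\Har_d$, that
\[
\dim\Har_d\leq\dim E_d\leq\dim\Har_{d+1}.
\]

The operator $A$ is invertible on the finite dimensional space $E_d$, and there $\|A^{-n}\|=O(k^{n(d+1)})$. So each $u\in E_d$ extends to an element $\tilde u$ of $\Har_{d+1}$ by the formula $\tilde u(k^nx)=A^{-n}u(x)$. This proves the second inequality.

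For the first, let $\tilde u\in\Har_d$ and $u_n=\tilde u(k^n\cdot)|_K$. Then $Au_{n+1}=u_n$ and $\|u_n\|_K=O(k^{nd})$. Let $\Pi$ be the spectral projection complementary to $E_d$. The spectral radius of $A\Pi$ is less than $k^{-d}$, so $\Pi u_n=A^j\Pi u_{n+j}\to0$ as $j\to\infty$. Hence $u_n\in E_d$ for all $n$. Since $A$ is injective on $E_d$, the map $\tilde u\mapsto u_0$ is injective. \qed

\subsection{Sliding the carpet}
The next result applies, for instance, to the family $K(z)$, $0<z<\frac1{14}$, of \cite[Example 7.5]{CQ2}.

\begin{theorem}\label{thm71}
Let $K$ and $K^{(n)}$, $n\geq1$, be $\USC$'s with the same $k,N$ and the same number of first holes, and let $K$ have separated holes. Suppose that, after suitable labelling, the $1$-squares and the closed first holes of $K^{(n)}$ converge in the Hausdorff metric to those of $K$. Then $Q(K^{(n)})\to Q(K)$.
\end{theorem}
\begin{proof}
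For large $n$, the carpets $K^{(n)}$ satisfy \eqref{sep} with a common $c_0$. Fix a type of chain, and let $e$ and $e_n$ be the exponents that Theorem \ref{power} gives for $K$ and $K^{(n)}$. Iterating Lemma \ref{submult}, we get
\[
e_n\leq\frac{\log\big(Ct^{(n)}(\ell)\big)}{\log\ell}\quad\text{ for every }\ell>1,
\]
where $t^{(n)}$ refers to $K^{(n)}$ and $C$ does not depend on $n$.

Fix $\ell$ and a smallest $2\ell$-taut tree for $K$. Its finitely many tiles for $K^{(n)}$ converge to its tiles for $K$. So for large $n$, every chain for $K^{(n)}$ corresponds to a chain for $K$, the tiles meeting $\partial\square$ are the same, and corresponding tiles are within Hausdorff distance $1/(2\ell)$. A chain for $K^{(n)}$ joining $x\in\partial\square$ to $y$ then has length at least
\[
\max\{1,\,2\ell|x-y|-1\}\geq\ell|x-y|.
\]
Thus $t^{(n)}(\ell)\leq t(2\ell)$ for large $n$. Letting $n\to\infty$ and then $\ell\to\infty$, we obtain $\limsup_ne_n\leq e$.

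For solid chains this says $\limsup_nQ(K^{(n)})\leq Q(K)$. For free chains it is the same inequality for the decreasing function $Q/(Q-1)$ of $Q$, so $\liminf_nQ(K^{(n)})\geq Q(K)$.
\end{proof}

\end{document}
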